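\documentclass{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem*{thmA}{Theorem \ref{thm:main}}
\newtheorem*{thmB}{Theorem \ref{thm:marked}}
\newtheorem*{corC}{Corollary \ref{cor:folds}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{paragr}[thm]{}
\numberwithin{equation}{thm}

\newcommand{\V}{\mathcal V}
\newcommand{\Vc}{\mathcal V^{\mathrm{co}}}
\newcommand{\Cat}{\mathrm{Cat}_\infty}
\newcommand{\Alg}{\operatorname{Alg}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\Fun}{\operatorname{Fun}}
\newcommand{\Lab}{\operatorname{Lab}}
\newcommand{\Ob}{\operatorname{Ob}}
\newcommand{\col}{\operatorname{col}}
\newcommand{\Mlt}{\mathrm{Mlt}}
\newcommand{\Sat}{\mathrm{Sat}}
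\newcommand{\Pres}{\mathrm{Pres}}
\newcommand{\bA}{\mathbf A}
\newcommand{\bP}{\mathbf P}
\newcommand{\op}{\mathrm{op}}

\title{Multitopic $\omega$-categories and $(\infty,\infty)$-categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A multitopic $\omega$-category, as conceived by Makkai, is a multitopic set in which every pasting diagram is indiscernible from a single cell. We prove that inverting the fibrewise surjections between multitopic $\omega$-categories yields the $\infty$-category of coinductively complete $(\infty,\infty)$-categories. A variant with marked cells yields all $(\infty,\infty)$-categories, and both statements hold for algebras over any coloured operad. As consequences we obtain the homotopy hypothesis for multitopic $\omega$-groupoids and a multitopic model for the homotopy theory of simplicial operads.
\end{abstract}
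\maketitle

\section*{Introduction}

An $\infty$-operad can be defined as a presheaf on a category of trees which has a filling property. No composition law is specified. Cisinski and Moerdijk proved that nothing is lost in this way: such presheaves have the same homotopy theory as simplicial operads \cite[Theorem 8.15]{CM}. In their setting, all cells above dimension one are invertible. The purpose of this paper is to prove a theorem of the same kind when no cell, in any dimension, is assumed to be invertible.

Shapes suited to this problem are obtained by iterating the formation of trees. They are the opetopes of Baez and Dolan \cite{BD}, or the multitopes of Hermida, Makkai and Power \cite{HMP}. In a multitopic set, the source of a $(k+1)$-cell is a tree of $k$-cells, called a pasting diagram, and its target is a single $k$-cell. This incidence relation is all there is: there are no degeneracies, no composites and no distinguished cells.

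Baez and Dolan define weak $n$-categories by means of universal cells, and define universality by a descending induction which starts above dimension $n$. For $n=\omega$ there is nowhere to start. Makkai \cite{Mak} proposed a definition which needs no induction. For a pasting diagram $\alpha$ in a multitopic set $X$, let $X\langle\alpha\rangle$ be the structure formed by the cells whose source contains $\alpha$ at a specified place, together with all the higher cells between them. A cell $a$ is a \emph{composite} of $\alpha$ if $X$ cannot tell the two apart, in the sense that there is a span of fibrewise surjections
\[
X\langle\alpha\rangle\longleftarrow E\longrightarrow X\langle a\rangle\, .
\]
A \emph{multitopic $\omega$-category} is a multitopic set in which every pasting diagram has a composite. The problem of comparing opetopic definitions with the others is raised at the end of \cite{BD} and in \cite{Mak2}; see also \cite{Lei}. The comparisons that we know of in the literature concern dimensions at most two \cite{Ch2}.

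We solve this problem for multitopic $\omega$-categories. Let $\V$ be the $\infty$-category of $(\infty,\infty)$-categories, that is, the limit of the standard $\infty$-categories of $(\infty,n)$-categories \cite{BSP} along the core functors. Let $\Vc\subset\V$ consist of the coinductively complete objects, in which every coinductively invertible cell is invertible; these have been studied recently in \cite{ORW,GH}. Makkai's condition makes sense over any coloured operad $O$, and defines a category $\Mlt(O)$ of \emph{multitopic $O$-algebras}. Multitopic $\omega$-categories are the case of the trivial operad $\eta$. Our main result is the following.

\begin{thmA}
For every operad $O$, the $\infty$-category obtained from $\Mlt(O)$ by inverting the fibrewise surjections is equivalent to $\Alg_O(\Vc)$. In particular, the homotopy theory of multitopic $\omega$-categories is that of coinductively complete $(\infty,\infty)$-categories.
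\end{thmA}

Thus the incidence relation determines all compositions and all their coherences. Moreover, the notion of identity on which Makkai bases his foundational programme is the homotopically correct one, for categories as well as for their cells.

\begin{corC}
Two multitopic $O$-algebras define equivalent algebras in $\Vc$ if and only if they are connected by a span of fibrewise surjections. Two parallel cells $a$ and $b$ of a multitopic $O$-algebra $X$ are equivalent if and only if $X\langle a\rangle$ and $X\langle b\rangle$ are connected by such a span.
\end{corC}

To reach all of $\V$, one records the invertible cells as a marking, subject to three conditions which we call saturation.

\begin{thmB}
For every operad $O$, the $\infty$-category $\Alg_O(\V)$ is obtained from the category of $O$-opetopic sets with a saturated marking by inverting the fibrewise surjections which preserve and reflect marked cells.
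\end{thmB}

By restriction, one obtains multitopic models for $(\infty,n)$-categories and for spaces (Cor.~\ref{cor:inftyn}). The same method gives one for the $\infty$-operads of \cite{CM} (Cor.~\ref{cor:operads}). These are equivalences of $\infty$-categories; we do not construct Quillen model structures. We formulate Makkai's condition in terms of operads rather than in the logical syntax of \cite{Mak}, and all statements refer to this formulation (see Remark \ref{rem:makkai}).

The proof uses the dendroidal description of $\infty$-operads once in each dimension. If $A$ is an $O$-algebra in $\V$ with a chosen set of objects, its hom objects form an algebra over a slice operad. This algebra is representable, and it determines $A$ if there are enough chosen objects. Choosing objects again and again produces an opetopic set, which we call a presentation of $A$. The slice construction and its iteration are due to Baez and Dolan. The representability theorem is a homotopical form of that of Hermida \cite{Her}. A similar iteration, with identity types in place of hom objects, appears in the work of Finster, Allioux and Sozeau \cite{FAS}, and indiscernibility is studied systematically, for signatures of finite height, in \cite{ANST}.

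The difficulty is to show that every multitopic algebra is a presentation. There is no top dimension, and Makkai's condition does not say when two cells are equivalent in a way that his spans visibly respect. We construct such a relation by a transfinite induction, carried out for all operads and all multitopic algebras at once. It allows us to cut a multitopic algebra into cores, and to reconstruct the lowest core through its Postnikov tower. At each stage, a span becomes an equivalence of modules, which the Yoneda lemma turns into a cocartesian operation.

The paper is organized as follows. Section \ref{sec:def} contains the definitions, and Section \ref{sec:equiv} the transfinite construction. Section \ref{sec:recall} collects what we need about $(\infty,\infty)$-categories and $\infty$-operads, and Section \ref{sec:rep} proves the representability theorem. In Section \ref{sec:pres} we introduce presentations, establish their universal property, and show that forgetting the presentation is a localization. In Section \ref{sec:wit} we prove that presentations satisfy Makkai's condition, and in Section \ref{sec:real} we prove the converse. The theorems above are deduced in Section \ref{sec:main}.

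\section{Multitopic algebras}\label{sec:def}

\begin{paragr}
An \emph{operad} is a small coloured symmetric operad in sets, and $\col O$ is its set of colours. It is \emph{$\Sigma$-free} if each $\Sigma_r$ acts freely on the set of all $r$-ary operations. Let $\mathcal C$ be an $\infty$-category with finite products. An \emph{$O$-algebra} in $\mathcal C$ is a functor $A$ from the category of operators $O^\otimes$ to $\mathcal C$ such that the inert maps exhibit $A(c_1,\dots,c_r)$ as the product of the $A(c_i)$; see \cite[2.4.2]{HA}. These form an $\infty$-category $\Alg_O(\mathcal C)$. Restriction along a map of operads $\varphi$ is written $\varphi^*$.
\end{paragr}

\begin{paragr}\label{par:slice}
The \emph{slice} $O^+$ of an operad $O$ is defined as follows \cite{BD}. Its colours are the operations of $O$. An operation $(f_1,\dots,f_r)\to f$ is an isomorphism class of planar trees with edges coloured in $\col O$, with $r$ numbered vertices labelled by $f_1,\dots,f_r$, and with an ordering of the leaves for which the composite in $O$ is $f$. The tree without vertices is allowed. Composition is the substitution of trees into vertices. The operad $O^+$ is $\Sigma$-free, and its algebras in sets are the operads over $O$ having the same colours as $O$.

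If $O$ is $\Sigma$-free, one may instead take the orbits of operations as colours, and forget the planar structures and the orderings of the leaves. This gives the \emph{reduced slice} \cite{KJBM}, which is again $\Sigma$-free. The projection from $O^+$ to the reduced slice is natural, fully faithful and surjective on colours, so the two have the same algebras.

One of two conventions is fixed throughout the paper: either we use all operads and slices, or we use $\Sigma$-free operads and reduced slices. The proofs are the same, and are written in the notation of the first.
\end{paragr}

\begin{paragr}
Let $S$ be a set over $\col O$, with fibres $S(c)$. A \emph{niche} is a pair $\alpha=(f;x)$, where $f\in O(c_1,\dots,c_r;c)$ and $x\in\prod_iS(c_i)$. A \emph{frame} is a triple $(f;x;y)$, where moreover $y\in S(c)$. The frames are the operations of an operad $O_S$ with set of colours $S$. We write $O_S^+$ for its slice.

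An \emph{$O$-opetopic set} $X$ is a sequence of sets $X_k$ over $\col O^k$, for $k\geq0$, where
\[
O^0=O\, ,\qquad O^{k+1}=(O^k)^+_{X_k}\, .
\]
The elements of $X_k$ are the \emph{$k$-cells}, and the colours of $O^k$ are their \emph{frames}. The \emph{shift} $X'=(X_1,X_2,\dots)$ is an $O^1$-opetopic set. Any notion defined in the lowest dimension is extended to all dimensions by applying it to the iterated shifts.

A morphism $\varphi:X\to Y$ of opetopic sets consists of a map $\varphi^0$ between the underlying operads and of maps $X_k\to Y_k$ over $\varphi^k$, where $\varphi^{k+1}$ is induced by the preceding data. It is a \emph{cover} if, for every $k$ and every frame $b\in\col O^k$, the map
\[
X_k(b)\to Y_k(\varphi^k b)
\]
is surjective. If all these maps are bijective, $X$ is the \emph{pullback} of $Y$ along $\varphi^0$; pullbacks exist along every map of operads. A \emph{fibrewise surjection} is a cover over the identity of $O$.
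\end{paragr}

\begin{paragr}\label{par:contexts}
Fix $O$, $S$ and a colour $c$, and adjoin to $S(c)$ a new element $*$. Let $L$ be the full suboperad of $O^+_{S\amalg\{*\}}$ on the frames in which $*$ either does not occur, or occurs exactly once and as an input. We call $L$ the \emph{operad of contexts}, and write $\iota:O^+_S\to L$ for the inclusion. In a tree which represents an operation of $L$, at most one edge is coloured $*$, and this edge is a leaf.

A niche $\alpha=(f;x)$ with output colour $c$ defines a map of operads
\[
\sigma_\alpha:L\to O^+_S\, ,\qquad \sigma_\alpha\,\iota=1\, ,
\]
which substitutes $\alpha$ for $*$. It sends the frame $(g;z_1,\dots,*,\dots,z_m;y)$, with $*$ in position $i$, to $(g\circ_if;z_1,\dots,x_1,\dots,x_r,\dots,z_m;y)$. In a tree, it replaces the leaf coloured $*$ by $r$ leaves attached to the same vertex. For $a\in S(c)$ we write $\sigma_a=\sigma_{(1;a)}$. When $S=X_0$, we let $X\langle\alpha\rangle$ and $X\langle a\rangle$ be the pullbacks of $X'$ along $\sigma_\alpha$ and $\sigma_a$.
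\end{paragr}

\begin{definition}\label{def:composite}
Let $X$ be an $O$-opetopic set, let $\alpha=(f;x)$ be a niche of $0$-cells with output colour $c$, and let $a\in X_0(c)$. The cell $a$ is a \emph{composite} of $\alpha$ if there is an $L$-opetopic set $E$ with two covers $p,q:E\to X'$, lying over $\sigma_\alpha$ and $\sigma_a$ respectively. Equivalently, there is a span of fibrewise surjections $X\langle\alpha\rangle\leftarrow E\to X\langle a\rangle$. We call $(E,p,q)$ a \emph{witness}. It is \emph{strong} if the pullback of $E$ along $\iota$ is $X'$, and $p$ and $q$ restrict to the identity of $X'$.

An \emph{identity} of $a$ is a composite, in $X'$, of the niche given by the tree without vertices whose edge is coloured $a$. A $1$-cell $u$ in the frame $(f;x;a)$ is \emph{universal} if there are a witness $(E,p,q)$ and a cell $e\in E_0(1;*;a)$ such that $p(e)=u$ and $q(e)$ is an identity of $a$.
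\end{definition}

\begin{definition}\label{def:mlt}
A \emph{multitopic $O$-algebra} is an $O$-opetopic set in which every niche, of any dimension, has a composite. We denote by $\Mlt(O)$ the category of multitopic $O$-algebras and of morphisms over the identity of $O$ which preserve universal cells. A \emph{multitopic $\omega$-category} is a multitopic $\eta$-algebra.
\end{definition}

\begin{rem}\label{rem:makkai}
With reduced slices, $\eta$-opetopic sets are the multitopic sets of \cite{HMP}, and niches are pasting diagrams; see \cite{Ch1,KJBM}. Definitions \ref{def:composite} and \ref{def:mlt} follow the scheme of \cite{Mak}, with $L$ in the role of Makkai's auxiliary signature. We do not give a formal dictionary with his syntax. Makkai asks that his spans restrict to the identity on the given multitopic set, that is, that witnesses be strong. We shall see that this makes no difference (Prop.~\ref{prop:universal}), and that one may equally well allow several occurrences of $*$ (Remark \ref{rem:holes}).
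\end{rem}

\begin{lemma}\label{lem:reflect}
Let $\varphi:X\to Y$ be a cover. If $\varphi(a)$ is a composite of $\varphi(\alpha)$, then $a$ is a composite of $\alpha$. In particular, if $Y$ is a multitopic algebra, then so is $X$.
\end{lemma}

\begin{proof}
Let $(F,\bar p,\bar q)$ be a witness in $Y$. The map $\varphi$ induces a map between the operads of contexts, which commutes with the substitutions. Over this map we construct $\psi:E\to F$, together with $p,q:E\to X'$ such that $\varphi p=\bar p\psi$ and $\varphi q=\bar q\psi$, by induction on the dimension. The cells of $E$ in a frame $b$ are the triples $(u,e,v)$ of cells in the frames $p(b)$, $\psi(b)$, $q(b)$ such that $\varphi(u)=\bar p(e)$ and $\varphi(v)=\bar q(e)$. Given $u$, we can choose $e$ and then $v$, since $\bar p$ and $\varphi$ are covers. So $p$ is a cover, and so is $q$ by symmetry. For the last assertion, lift a composite of $\varphi(\alpha)$ to $X$, and note that the shift of a cover is a cover.
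\end{proof}

\begin{paragr}\label{par:cocart}
Let $P$ be an $O^+_S$-algebra in $\mathcal C$. A point $u$ of $P(f;x;a)$, that is, a map from the terminal object, is \emph{cocartesian} if the map
\[
-\circ_iu:P(\sigma_ab)\to P(\sigma_{(f;x)}b)
\]
is an equivalence for every colour $b$ of $L$ containing $*$, where $i$ is the position of $*$. We say that $P$ is \emph{representable} if every niche is the source of a cocartesian point. The following facts are immediate from the definition, as in \cite{Her}.
\begin{itemize}
\item[(a)] If $u$ is cocartesian, any point of $P(f;x;a')$ is of the form $e\circ u$, with $e$ a point of $P(1;a;a')$. It is cocartesian if and only if $e$ is invertible.
\item[(b)] Hence, if $P$ is representable, a point is cocartesian if and only if its class is cocartesian in the operad $\pi_0\Map(*,P)$. A map out of $P$ preserves all cocartesian points as soon as it preserves one for each niche.
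\item[(c)] Cocartesian points are stable under composition and permutation. So, if $P$ is a representable algebra in sets, the isomorphism classes in the categories $P(1_c;-;-)$ form an $O$-algebra, in which $f[x]=[a]$ if and only if $P(f;x;a)$ has a cocartesian point.
\end{itemize}
\end{paragr}

\begin{lemma}\label{lem:yoneda}
If $\theta:\sigma_a^*P\to\sigma_\alpha^*P$ is an equivalence of $L$-algebras, then the image $u$ of $1_a$ under the component of $\theta$ at $(1;*;a)$ is cocartesian.
\end{lemma}

\begin{proof}
Let $b$ contain $*$ in position $i$, and put $b_a=\iota\sigma_ab$. The operad $L$ has a binary operation $\circ_i$ from $(b_a,(1;*;a))$ to $b$, and $\theta$ commutes with it. Fixing $1_a$ as the second argument, we obtain a homotopy $\theta_b\simeq(-\circ_iu)\,\theta_{b_a}$. Both $\theta_b$ and $\theta_{b_a}$ are equivalences.
\end{proof}

\section{Equivalences between cells}\label{sec:equiv}

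This section is elementary. We show that a multitopic algebra carries a canonical marking which all witnesses respect.

\begin{definition}\label{def:sat}
A \emph{marking} of an opetopic set $X$ is a set of cells of positive dimension. The marked cells of dimension at least two form a marking of $X'$. A cover of marked opetopic sets is \emph{exact} if it preserves and reflects marked cells. A marking is \emph{saturated} if $X$ and all its iterated shifts satisfy the following conditions.
\begin{itemize}
\item[(S1)] There are quotients $\pi X(c)$ of the sets $X_0(c)$, and an $O$-algebra structure on $\pi X$, such that $f[x]=[y]$ if and only if the frame $(f;x;y)$ contains a marked cell. (This determines $\pi X$.)
\item[(S2)] A $1$-cell is marked if and only if its class in $\pi X'$ is cocartesian.
\item[(S3)] Every niche of $0$-cells has a composite with a witness $(E,p,q)$ such that $p$ and $q$ are both exact, for some marking of $E$.
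\end{itemize}
We denote by $\Sat$ the category of opetopic sets with a saturated marking and of morphisms which preserve marked cells, and by $\Sat(O)$ its fibre over $O$.
\end{definition}

\begin{lemma}\label{lem:transfinite}
For each ordinal $\lambda$ and each multitopic algebra $X$, over any operad $O$, there are equivalence relations $\approx_\lambda$ on the sets $X_0(c)$, with quotients $\pi_\lambda X(c)$, which have the following properties.
\begin{itemize}
\item[(a)] There is a unique $O$-algebra structure on $\pi_\lambda X$ such that $f[x]=[a]$ whenever $a$ is a composite of $(f;x)$.
\item[(b)] Any cover $\varphi:X\to Y$ of multitopic algebras induces an isomorphism of algebras $\pi_\lambda X\cong\varphi^*\pi_\lambda Y$.
\item[(c)] The class of a universal $1$-cell is cocartesian in $\pi_\lambda X'$, and $\pi_\lambda X'$ is representable.
\item[(d)] The relation $\approx_0$ is the total one. We have $x\approx_{\lambda+1}y$ if and only if $x$ and $y$ are isomorphic in the category $\pi_\lambda X'(1_c;-;-)$. For a limit ordinal $\lambda$, the relation $\approx_\lambda$ is the intersection of the preceding ones.
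\end{itemize}
\end{lemma}

\begin{proof}
We take (d) as a definition, and prove the rest by induction on $\lambda$, for all $O$ and $X$ simultaneously. In (b), it is always enough to check that $\varphi$ preserves and reflects $\approx_\lambda$. Indeed, by Lemma \ref{lem:reflect}, each niche of $X$ has a composite whose image is a composite, so that the resulting bijection respects the operations.

We first show that (a) and (b) for $\lambda$ imply (c) for $\lambda$. Let $(E,p,q)$ witness that $a$ is a composite of $\alpha$. By Lemma \ref{lem:reflect}, $E$ is a multitopic $L$-algebra. Hence (b) gives isomorphisms of $L$-algebras
\[
\sigma_a^*\pi_\lambda X'\cong\pi_\lambda E\cong\sigma_\alpha^*\pi_\lambda X'\, .
\]
If $e\in E_0(1;*;a)$ and $q(e)$ is an identity, the composed isomorphism sends $1_a$ to the class of $p(e)$, which is therefore cocartesian (Lemma \ref{lem:yoneda}). Such a cell $e$ exists because $q$ is a cover. This proves (c).

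For $\lambda=0$, property (a) holds because composites exist, and (b) is clear. For a successor $\lambda+1$, we have just seen that each composite is the target of a cocartesian point of $\pi_\lambda X'$, so that (a) follows from \ref{par:cocart}(c). Property (b) holds because $\varphi$ induces fully faithful functors between the categories which appear in (d), by (b) for $\lambda$ and $X'\to Y'$. For a limit ordinal, $\pi_\lambda X$ is the image of $X_0$ in $\prod_{\mu<\lambda}\pi_\mu X$. It is a subalgebra because composites exist, and (b) is again clear.
\end{proof}

\begin{paragr}
The relations $\approx_\lambda$ decrease with $\lambda$. This follows by induction from the observation that, if $\approx_\lambda$ is contained in $\approx_\mu$ on $X_1$, then $\pi_\lambda X'\to\pi_\mu X'$ is a map of operads, so that $\approx_{\lambda+1}$ is contained in $\approx_{\mu+1}$ on $X_0$. For a given $X$, the relations therefore become constant in all dimensions. We write $\approx$ and $\pi_\infty$ for their eventual value and for the corresponding quotient. The \emph{canonical marking} of $X$ consists of the $1$-cells whose class in $\pi_\infty X'$ is cocartesian, and of the analogous cells of the iterated shifts.
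\end{paragr}

\begin{prop}\label{prop:canonical}
The canonical marking is saturated and contains the universal cells. Every cover of multitopic algebras is exact for the canonical markings.
\end{prop}

\begin{proof}
Let $\varphi:X\to Y$ be a cover, so that $\pi_\infty X'\cong\varphi^*\pi_\infty Y'$. A point whose image is cocartesian is then cocartesian. As $\varphi$ is surjective on the $0$-cells of each colour, every niche of $X$ is the source of such a point. By \ref{par:cocart}(b), $\varphi$ also preserves cocartesian points. Thus covers are exact, and this implies (S3). Condition (S2) holds by definition. Condition (S1) follows from \ref{par:cocart}(c), since $\pi_\lambda X=\pi_{\lambda+1}X$ for large $\lambda$. Universal cells are marked by Lemma \ref{lem:transfinite}(c).
\end{proof}

\section{$(\infty,\infty)$-categories and $\infty$-operads}\label{sec:recall}

The material of this section is known. We put it in the form in which it will be used.

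\begin{paragr}\label{par:V}
Let $\Delta^\infty$ be the category of sequences $([k_1],[k_2],\dots)$ of objects of $\Delta$ with almost all $k_i$ equal to $0$. It is the union of the categories $\Delta^n$, it has a terminal object $0$, and $\Delta^\infty\cong\Delta\times\Delta^\infty$. We let $\V$ be the $\infty$-category of presheaves of spaces on $\Delta^\infty$ whose restriction to each $\Delta^n$ is an $n$-fold complete Segal space \cite{BSP}. Since the restriction from $\Delta^{n+1}$ to $\Delta^n$ is the core functor, this is the $\infty$-category described in the introduction.

By the inductive definition of $n$-fold complete Segal spaces, a presheaf $Y$ on $\Delta\times\Delta^\infty$ lies in $\V$ if and only if the following hold: $Y_{0,\theta}$ is constant in $\theta$; each $Y_{\bullet,\theta}$ is a Segal space; $Y_{\bullet,0}$ is complete; and the fibres $Y(x,y)$ of $Y_{1,\bullet}\to Y_{0,\bullet}\times Y_{0,\bullet}$ lie in $\V$. We put $\Ob Y=Y_{0,0}=\Map(*,Y)$. The objects of $Y(x,y)$ are called \emph{arrows}. By completeness, the space of invertible arrows from $x$ to $y$ is the space of paths from $x$ to $y$ in $\Ob Y$.

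The $(\infty,n)$-categories form the full subcategory $\V_n$ of presheaves which depend only on the first $n$ variables. In particular, $\V_0$ is the $\infty$-category of spaces. Restriction to these variables defines a product preserving right adjoint $\kappa_n:\V\to\V_n$ to the inclusion. We have $Y=\varinjlim_n\kappa_nY$ as presheaves, and $(\kappa_nY)(x,y)=\kappa_{n-1}(Y(x,y))$ for $n\geq1$.
\end{paragr}

\begin{paragr}\label{par:embedding}
A Segal space is the same thing as an $\infty$-category with an essentially surjective map from a space \cite{AF}. Let $I=(\Delta^\infty)^\op$. For $Y$ in $\V$, let $Y_\theta$ be the $\infty$-category associated to $Y_{\bullet,\theta}$. The constant diagram $Y_{0,\bullet}$ is left Kan extended from the initial object $0$ of $I$, where its value is the space of objects of $Y_0$. Hence $Y\mapsto(Y_\theta)_\theta$ is a fully faithful functor $\V\to\Fun(I,\Cat)$. It preserves finite products. Its image consists of the diagrams for which each $Y_0\to Y_\theta$ is essentially surjective and each presheaf $\theta\mapsto\Map_{Y_\theta}(x,y)$ lies in $\V$.
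\end{paragr}

\begin{paragr}\label{par:coind}
Define relations $\approx_\lambda$ on the objects of all $Y$ in $\V$ as follows. The relation $\approx_0$ is the total one. We have $x\approx_{\lambda+1}y$ if there are arrows $u:x\to y$ and $v:y\to x$ with $vu\approx_\lambda1_x$ and $uv\approx_\lambda1_y$. At limit ordinals we take intersections. Two objects are \emph{coinductively equivalent}, written $x\approx y$, if they are related for all $\lambda$. We say that $Y$ is \emph{coinductively complete} if, in $Y$ and in all its iterated hom objects, coinductively equivalent objects are equivalent. This amounts to asking that all coinductively invertible cells be invertible; compare \cite{ORW}. Such $Y$ form the full subcategory $\Vc$. It contains each $\V_n$, because there $\approx_{n+1}$ is already the relation of equivalence.
\end{paragr}

\begin{paragr}\label{par:facts}
We use two results on $\infty$-operads.
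\begin{itemize}
\item[(a)] For an $\infty$-operad $Q$ and a map of spaces $Z\to\Ob Q$, define a dendroidal space by
\[
N(Q,Z)_T=\Map(T,Q)\times_{(\Ob Q)^{E(T)}}Z^{E(T)}\, ,
\]
where $E(T)$ is the set of edges of the tree $T$. Then $N$ restricts to an equivalence from the pairs in which $Z\to\Ob Q$ is surjective on components to the dendroidal Segal spaces. This combines the completion of dendroidal Segal spaces \cite{CM2} with the comparison theorem of \cite{HM}; see also \cite{Hau}. For an ordinary operad, $N(O,S)$ is the dendroidal nerve $N_d(O_S)$.
\item[(b)] The $\infty$-category $\Alg_O(\Cat)$ is equivalent to that of cocartesian fibrations of $\infty$-operads $Q\to O$ and of maps which preserve cocartesian operations \cite[2.4.2]{HA}. This equivalence is natural in $O$ \cite[Appendix A]{GHN}.
\end{itemize}
The next statement is a relative form of the description of algebras over the operad for operads given by Chu and Haugseng \cite[Section 5]{CH}. We include the argument.
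\end{paragr}

\begin{prop}\label{prop:slice}
The $\infty$-category of $O^+$-algebras in spaces is equivalent, naturally in $O$, to that of dendroidal Segal spaces $R$ over $N_d(O)$ such that $R_\eta\to\col O$ is an equivalence.
\end{prop}

\begin{proof}
Let $\mathcal T$ be the opposite of the category of trees over $O$. Each tree is equipped with a planar structure and a numbering of its vertices, which morphisms need not respect. The dendroidal spaces of the statement are the functors $R$ from $\mathcal T$ to spaces such that $R(T)$ is the product of the values of $R$ on the corollas of $T$. Taking the list of vertices defines a functor $v:\mathcal T\to(O^+)^\otimes$, natural in $O$. The restriction $v^*$ sends algebras to such functors $R$, and is conservative on algebras.

We compute the right Kan extension $v_*R$ at $b=(f_1,\dots,f_r)$. It is the limit of $R(T)$ over the maps $b\to v(T)$. An active map to $v(T)$ is the same thing as a substitution of trees into the vertices of $T$. Moreover, a map of trees factors uniquely as such a substitution followed by the inclusion of a subtree. Hence the inert--active factorization provides a right adjoint to the inclusion of the full subcategory of inert maps $b\to v(T)$, and the limit may be taken over this subcategory.

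Let $o_i$ be its object given by the corolla labelled $f_i$ and the $i$th projection. An inert map $b\to v(T)$ has exactly one morphism to $o_i$ if $i$ corresponds to a vertex of $T$, and has none otherwise. On this subcategory, $R$ is therefore the product of the right Kan extensions of its values at the $o_i$. We get $v_*R(b)\simeq\prod_iR(o_i)$. So $v_*R$ is an algebra and $v^*v_*R\to R$ is an equivalence, which proves the proposition.
\end{proof}

\section{Representability}\label{sec:rep}

\begin{paragr}
Let $\bA$ be the $\infty$-category of pairs $(O,A)$ with $A$ in $\Alg_O(\V)$. A morphism $(O,A)\to(O',B)$ consists of a map $\varphi:O\to O'$ and a map $A\to\varphi^*B$. It is \emph{cartesian} if the latter is an equivalence.

A \emph{pointing} of $A$ is a set $S$ with a map $s:S\to\coprod_c\Ob A(c)$. It is \emph{surjective} if it is surjective on components. Let $\bP$ be the $\infty$-category of pointed algebras $(O,A,S,s)$, and $\bP^s$ the full subcategory where $s$ is surjective. The projection of $\bP$ to the category of pairs $(O,S)$ is a cartesian fibration. Its cartesian morphisms are those which are cartesian in $\bA$.
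\end{paragr}

\begin{paragr}\label{par:D}
We construct a functor $D:\bP\to\bA$ lying over $(O,S)\mapsto O^+_S$. By \ref{par:embedding} and \ref{par:facts}(b), an algebra $A$ gives a diagram of cocartesian fibrations $Q_\theta\to O$ indexed by $I$. A pointing gives compatible maps $S\to\Ob Q_0\to\Ob Q_\theta$. By Proposition \ref{prop:slice}, the map $N(Q_\theta,S)\to N_d(O_S)$ defines an $O^+_S$-algebra $P_\theta$ in spaces. Each step is functorial in $\theta$ and in the pointed algebra, and we put $D(A,s)=(P_\theta)_\theta$. Since $Q_\theta\to O$ is cocartesian, there is a natural equivalence
\begin{equation}\label{eq:D}
D(A,s)(f;x;y)\simeq A(c)\bigl(f(sx),sy\bigr)\, .
\end{equation}
Thus $D(A,s)$ is an algebra in $\V$, whose points are arrows of $A$. Formula \eqref{eq:D} also shows that $D$ preserves cartesian morphisms.
\end{paragr}

\begin{thm}\label{thm:rep}
The functor $D$ induces an equivalence from $\bP^s$ to the $\infty$-category of triples $(O,S,P)$, where $P$ is a representable $O^+_S$-algebra in $\V$, and of morphisms which preserve cocartesian points. The cocartesian points of $D(A,s)$ are the invertible arrows.
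\end{thm}

\begin{proof}
We first consider algebras $A$ in $\Cat$ and algebras $P$ in spaces. By Proposition \ref{prop:slice} and \ref{par:facts}(a), a triple $(O,S,P)$ amounts to a map of $\infty$-operads $Q\to O$ together with an essentially surjective map $S\to\Ob Q$ which lifts $S\to\col O$. Suppose that $Q\to O$ is a cocartesian fibration. Then the cocartesian points of $P$ are its cocartesian operations, which correspond to the invertible arrows under \eqref{eq:D}. So $P$ is representable if each $S(c)$ maps essentially surjectively to the fibre $Q_c$.

Conversely, let $P$ be representable. Every object of $Q^\otimes$ is equivalent to a sequence of elements of $S$. An arrow of $O^\otimes$ out of the image of such a sequence is an inert arrow followed by a sequence of operations. Lift each of these operations to a cocartesian point of $P$. The mapping spaces of $Q^\otimes$ over a given arrow of $O^\otimes$ are products of values of $P$, so the result is a cocartesian arrow. Hence $Q\to O$ is a cocartesian fibration.

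Next, any object of $Q_c$ is the target of an equivalence out of some $x\in S$, lying over an invertible operation $f$. This equivalence is a cocartesian lift of $f$. Its target is therefore equivalent in $Q_c$ to the target of a cocartesian point with source $(f;x)$, which belongs to $S(c)$. In view of \ref{par:facts}(b), this proves the special case, morphisms included.

We now turn to the general case. By \ref{par:embedding}, and since $0$ is initial in $I$, an object of $\bP^s$ is the same thing as an $I$-diagram of surjectively pointed algebras in $\Cat$, with $O$ and $S$ constant, whose presheaves of mapping spaces lie in $\V$. By the special case, this is an $O^+_S$-algebra $P$ in $\V$ such that every $P_\theta$ is representable and every transition map preserves cocartesian points. Now a point of $P$ is a point of $P_0$, and it is cocartesian if and only if its images in all the $P_\theta$ are. By \ref{par:cocart}(b), the preceding condition therefore means precisely that $P$ is representable. For the same reason, a map between such algebras preserves cocartesian points if and only if it does so for each $\theta$.
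\end{proof}

\begin{cor}\label{cor:rep}
Let $(A,s)$ and $(B,t)$ be $O$-algebras pointed by the same set $S$ over $\col O$, with $s$ surjective. Then $D$ identifies the space of maps $A\to B$ under $S$ with the union of those components of $\Map(D(A,s),D(B,t))$ which send invertible arrows to invertible arrows.
\end{cor}

\begin{proof}
Extend $t$ to a surjective pointing $t'$ by a set $S'\supset S$. The morphism $(B,t)\to(B,t')$ is cartesian, and so is its image under $D$. The assertion is thus the theorem, applied to the morphisms $(A,s)\to(B,t')$ which lie over $(O,S)\to(O,S')$.
\end{proof}

\section{Presentations}\label{sec:pres}

\begin{paragr}\label{par:lab}
A \emph{labelling} $s$ of an $O$-opetopic set $X$ in an algebra $A\in\Alg_O(\V)$ is a sequence of pointings $s_k$ of $O^k$-algebras $A^k$ by the sets $X_k$, where
\[
A^0=A\, ,\qquad A^{k+1}=D(A^k,s_k)\, .
\]
A cell of positive dimension is \emph{invertible} if its label is an invertible arrow. The labelling is a \emph{presentation} of $A$ if every $s_k$ is surjective. It is an \emph{$m$-presentation} if $A$ is an algebra in $m$-truncated spaces and $s_0,\dots,s_{m+1}$ are surjective.

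The triples $(X,A,s)$, over varying operads, form an $\infty$-category: the limit of the tower
\[
\cdots\to\bP\times_\bA\bP\times_\bA\bP\to\bP\times_\bA\bP\to\bP\, ,
\]
where the fibre products are taken along $D$ on the left and along the forgetful functor on the right. Replacing $\bP$ by $\bP^s$, we get the full subcategory $\Pres$ of presentations. Its fibre over $O$ is $\Pres(O)$.

The labellings of $X$ in $A$ form a space $\Lab(X,A)$, covariant in $A$. It is the limit of a tower whose successive fibres are the spaces of pointings of $A^k$ by $X_k$. If $X$ is marked, $\Lab^\natural(X,A)$ denotes the union of the components in which all marked cells are invertible. A labelling $s$ in $A$ induces, for each $B$, a map
\[
s^*:\Map(A,B)\to\Lab(X,B)\, .
\]

Since $D$ preserves cartesian morphisms, the triples $(X,A,s)$ form a cartesian fibration over opetopic sets. Explicitly, a labelling $t$ of $Y$ in $B$ pulls back along $\varphi:X\to Y$ to a labelling $\varphi^*t$ in $\varphi^*B$, with $(\varphi^*B)^k(b)\simeq B^k(\varphi^kb)$. The space of morphisms $(X,A,s)\to(Y,B,t)$ over $\varphi$ is the fibre of $s^*$ over $\varphi^*t$. Presentations and $m$-presentations are stable under pullback along covers.

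For algebras in spaces, the values of $D$ are path spaces, and these commute with limits. By induction along the tower which defines $\Lab$, we thus have
\begin{equation}\label{eq:lim}
\Lab(X,\varprojlim\nolimits_mB_m)\simeq\varprojlim\nolimits_m\Lab(X,B_m)
\end{equation}
for any tower of algebras $B_m$ in spaces.
\end{paragr}

\begin{paragr}
If $X$ is marked, its \emph{$n$th core} $X^{[n]}\subset X$ consists of all cells of dimension at most $n$ and, inductively, of the marked cells of higher dimension whose frame lies in $X^{[n]}$. We have $(X^{[n]})'=(X')^{[n-1]}$ for $n\geq1$. Since $X^{[n]}$ agrees with $X$ up to dimension $n$, we also have
\begin{equation}\label{eq:cores}
\Lab^\natural(X,B)\simeq\varprojlim\nolimits_n\Lab^\natural(X^{[n]},B)\, .
\end{equation}
An exact cover induces exact covers between the cores.
\end{paragr}

\begin{lemma}\label{lem:core}
The map $\Lab(X,\kappa_nB)\to\Lab(X,B)$ is the inclusion of the components in which all cells of dimension $>n$ are invertible. If $s$ is a presentation of $A$, and $X$ is marked by its invertible cells, then $s$ restricts to a presentation of $\kappa_nA$ by $X^{[n]}$.
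\end{lemma}

\begin{proof}
Suppose that the cells of dimension $<k$ are labelled in $\kappa_nB$. By \eqref{eq:D} and \ref{par:V}, we have $(\kappa_nB)^k=\kappa_{n-k}(B^k)$ for $k\leq n$. For $k>n$, induction and completeness show that $(\kappa_nB)^k$ is the union of the components of $\kappa_0(B^k)$ which consist of invertible arrows. So $(\kappa_nB)^k\to B^k$ is an equivalence on objects in the first case, and the inclusion of the invertible arrows in the second. Both assertions follow.
\end{proof}

\begin{lemma}\label{lem:truncated}
Let $s$ be a labelling of $X$ in an algebra $A$ in spaces, let $m\geq-2$, and assume that $s_0,\dots,s_{m+1}$ are surjective. Then $s^*:\Map(A,B)\to\Lab(X,B)$ is an equivalence for every algebra $B$ in $m$-truncated spaces.
\end{lemma}

\begin{proof}
If $m=-2$, all the algebras $B^k$ are terminal, and both sides are contractible. Otherwise, consider the fibres of both sides over a pointing $t_0$ of $B$ by $X_0$. By Corollary \ref{cor:rep}, the map between these fibres is $\Map(A^1,B^1)\to\Lab(X',B^1)$. As $B^1$ is $(m-1)$-truncated, we conclude by induction.
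\end{proof}

\begin{prop}\label{prop:UP}
Let $s$ be a presentation of $A$ by $X$, and mark the invertible cells. Then $s^*:\Map(A,B)\to\Lab^\natural(X,B)$ is an equivalence for every $B$ in $\Alg_O(\V)$.
\end{prop}

\begin{proof}
Suppose first that $A$ is an algebra in spaces. All cells of positive dimension are marked, so Lemma \ref{lem:core} allows us to replace $B$ by $\kappa_0B$. Truncation preserves finite products, so an algebra in spaces is the limit of its truncations. The assertion then follows from Lemma \ref{lem:truncated} and \eqref{eq:lim}.

Suppose next that $A$ is an algebra in $\V_n$ with $n\geq1$, and take fibres over a pointing $t_0$ of $B$. Since $A^1$ is an algebra in $\V_{n-1}$, we have $\Map(A^1,B^1)\simeq\Lab^\natural(X',B^1)$ by induction. As $s_1$ is surjective, a map $A^1\to B^1$ preserves invertible arrows if and only if the corresponding labelling makes the marked $1$-cells of $X$ invertible. We conclude by Corollary \ref{cor:rep}.

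In general, we have $\Map(A,B)\simeq\varprojlim_n\Map(\kappa_nA,B)$. By Lemma \ref{lem:core} and the preceding case, $\Map(\kappa_nA,B)\simeq\Lab^\natural(X^{[n]},B)$. These equivalences are compatible as $n$ varies, because the lifts of labellings in that lemma are unique. It remains to apply \eqref{eq:cores}.
\end{proof}

\begin{paragr}
Call an inclusion of finite posets $K\subset K'$ \emph{elementary} if $K$ is upward closed and if, for each $j\in K'$, the set $\{k\in K\mid k\geq j\}$ is empty or has a least element $j^+$. Call an isofibration of $\infty$-categories \emph{flexible} if it has the right lifting property with respect to elementary inclusions. Flexible functors are stable under pullback, composition and limits of towers. The first half of the next proof is a version of an argument of Hinich \cite[1.3.6]{Hin}.
\end{paragr}

\begin{lemma}\label{lem:flexible}
A flexible functor $F:\mathcal C\to\mathcal D$ exhibits $\mathcal D$ as the localization of $\mathcal C$ at the class $W$ of maps which $F$ inverts.
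\end{lemma}

\begin{proof}
By \cite[Theorem 3.8]{MG}, the localization is the $\infty$-category generated by the simplicial space $[n]\mapsto|\Fun([n],\mathcal C)^W|$. Here the superscript denotes the subcategory of natural transformations with components in $W$. This subcategory maps to the space $\Map([n],\mathcal D)$. It thus suffices to prove that the fibre $\mathcal F$ of $\Fun([n],\mathcal C)\to\Fun([n],\mathcal D)$ over each object is weakly contractible.

By subdivision, every map from a sphere to $|\mathcal F|$ is represented by a functor $J\to\mathcal F$ from a finite poset. Let $J'$ be obtained from $J\times[1]$ by adjoining an element which lies above the elements of $J\times\{0\}$ only. It deformation retracts onto the cone on $J\times\{0\}$, so it is contractible. The inclusion $(J\times\{1\})\times[n]\subset J'\times[n]$ is elementary, hence $J\to\mathcal F$ extends to $J'$. This includes the case of an empty $J$, and proves the lemma.
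\end{proof}

\begin{prop}\label{prop:flexible}
The forgetful functor $\Pres\to\bA$ is flexible.
\end{prop}

\begin{proof}
It suffices to treat $\bP^s\to\bA$. This is a pullback of the functor $(S\to Z)\mapsto Z$, defined on maps from a set to a space which are surjective on components. We show that the latter functor is flexible.

Let $i:K\subset K'$ be elementary, let $Z$ be a diagram of spaces on $K'$, and let $S\to i^*Z$ be an objectwise surjection from a diagram of sets. For $j\notin K$, choose a set $G_j$ with a surjection $G_j\to Z(j)$. If $j^+$ exists, choose also a lift of $G_j\to Z(j^+)$ to $S(j^+)$. Put $R=\coprod_{j\notin K}K'(j,-)\times G_j$. The restriction of $K'(j,-)$ to $K$ is either empty or $K(j^+,-)$. So our choices give a map $R\to Z$ and a map $i^*R\to S$ over $i^*Z$.

The left Kan extension $i_!$ is the extension by the empty set. Hence the pushout $i_!S\amalg_{i_!i^*R}R$ of diagrams of spaces agrees with $S$ on $K$ and with $R$ elsewhere. It is a diagram of sets, with an objectwise surjection to $Z$ which extends the given one.
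\end{proof}

\section{Construction of witnesses}\label{sec:wit}

\begin{lemma}\label{lem:span}
Let $j:C\to M$, $p:M\to A$ and $q:M\to B$ be morphisms of $\bA$, with $p$ and $q$ cartesian. Let $Z$, $X$, $Y$ be presentations of $C$, $A$, $B$, and suppose given lifts $Z\to X$ and $Z\to Y$ of $pj$ and $qj$ to $\Pres$.
\begin{itemize}
\item[(a)] These lifts factor, over $j$, $p$ and $q$, through a presentation $E$ of $M$ such that $E\to X$ and $E\to Y$ are covers.
\item[(b)] Assume moreover that $j$ is cartesian and lies over an injective map of operads, and that $Z\to X$ and $Z\to Y$ are covers. Then we may arrange that $Z$ is the pullback of $E$ along $j$.
\end{itemize}
In both cases, if $b$ is a colour outside the image of $j$, any pair of $0$-cells in $X_0(pb)\times Y_0(qb)$ whose labels are equivalent in $M(b)$ comes from a cell in $E_0(b)$.
\end{lemma}

\begin{proof}
For each colour $b$ of the operad underlying $M$, we have $A(pb)\simeq M(b)\simeq B(qb)$. Form the fibre product of spaces
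\[
H(b)=X_0(pb)\times_{\Ob M(b)}Y_0(qb)\, .
\]
It surjects onto $X_0(pb)$, onto $Y_0(qb)$ and onto $\pi_0\Ob M(b)$. To solve the factorization problem in $\bP$ is to factor the given map $Z_0\to\coprod_bH(b)$ through a set $E_0$.

In case (a), let $E_0$ be the disjoint union of $Z_0$ and of one point in each component of each $H(b)$. In case (b), add these points only when $b$ is outside the image of $j$. In either case $E_0(b)$ surjects onto $X_0(pb)$, $Y_0(qb)$ and $\pi_0\Ob M(b)$; for the colours omitted in case (b), this holds by the additional assumptions. Now apply $D$. We obtain a diagram satisfying the same hypotheses, with presentations $Z'$, $X'$, $Y'$, and we iterate.
\end{proof}

\begin{prop}\label{prop:witness}
Let $s$ be a presentation of $A$ by $X$, and mark the invertible cells. Every invertible cell $u$ is universal, by means of a strong witness whose two covers are exact. In particular, $a$ is a composite of $(f;x)$ whenever $f(sx)\simeq sa$.
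\end{prop}

\begin{proof}
We may assume that $u$ is a $1$-cell, with source $\alpha=(f;x)$ and target $a$. Put $P=A^1$. The point $s(u)$ of $P$ is cocartesian by Theorem \ref{thm:rep}.

We first turn composition with $s(u)$ into a map of $L$-algebras. Let $O^1[u]$ be the operad obtained from $O^1$ by freely adding a constant of colour $(f;x;a)$. Since $O^1$ is $\Sigma$-free, \cite[Proposition 3.6]{CM} says that attaching the corresponding corolla to $N_d(O^1)$ gives a dendroidal set whose inclusion into $N_d(O^1[u])$ is inner anodyne. So $O^1[u]$ has the same universal property among $\infty$-operads, and the pair $(P,s(u))$ defines an $O^1[u]$-algebra.

For a colour $b$ of $L$, let $\tau_b:\sigma_ab\to\sigma_\alpha b$ be the unary operation $-\circ_iu$ of $O^1[u]$ if $b$ contains $*$ in position $i$, and the identity otherwise. These operations form a natural transformation between the two maps $L\to O^1[u]$ given by $\sigma_a$ and $\sigma_\alpha$. Indeed, for a tree with a leaf coloured $*$, both composites in the naturality condition are obtained by grafting a vertex labelled $u$ onto that leaf. Applying our algebra, we obtain a map of $L$-algebras
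\[
\tau:\sigma_a^*P\to\sigma_\alpha^*P
\]
which restricts along $\iota$ to the identity of $P$. It is an equivalence because $s(u)$ is cocartesian.

Put $M=\sigma_a^*P$. We have cartesian morphisms $j:P\to M$ over $\iota$ and $q:M\to P$ over $\sigma_a$. The map $\tau$ gives a cartesian morphism $p:M\to P$ over $\sigma_\alpha$. Both $pj$ and $qj$ are the identity. Lemma \ref{lem:span}(b), applied to three copies of $X'$, produces a strong witness $(E,p,q)$. Its covers are exact when we mark the invertible cells of $E$, since they lift cartesian morphisms. If $f(sx)\simeq sa$, then the frame $(f;x;a)$ contains an invertible cell, because $s_1$ is surjective. So the last assertion is proved, in all dimensions.

Finally, choose $w\in X_1(1;a;a)$ with $s(w)\simeq1_{sa}$. By what we have just shown, $w$ is an identity of $a$. As $\tau(1_{sa})\simeq s(u)$, the last clause of Lemma \ref{lem:span} provides $e\in E_0(1;*;a)$ with $p(e)=u$ and $q(e)=w$.
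\end{proof}

\begin{rem}\label{rem:holes}
One may enlarge $L$ by allowing any number of inputs coloured $*$. A witness for the larger operad restricts to one for $L$. Conversely, the proof above produces strong witnesses for the larger operad: one grafts $u$ at every occurrence of $*$. In view of Section \ref{sec:main}, the two operads therefore lead to the same category $\Mlt(O)$.
\end{rem}

\begin{cor}\label{cor:saturated}
If $s$ is a presentation of $A$ by $X$, the invertible cells form a saturated marking, with $\pi X=\pi_0\Ob A$. In particular, $X$ is a multitopic algebra. Moreover, two $0$-cells of the same colour satisfy $x\approx y$ if and only if $sx\approx sy$ in the sense of \ref{par:coind}.
\end{cor}

\begin{proof}
Condition (S1) follows from the surjectivity of $s_0$ and $s_1$. Condition (S2) follows from Theorem \ref{thm:rep} and \ref{par:cocart}(b), and (S3) from the proposition.

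We prove by induction on $\lambda$, for all presentations, that $x\approx_\lambda y$ if and only if $sx\approx_\lambda sy$. Only the successor case needs an argument. Every arrow between $sx$ and $sy$ is equivalent to the label of a $1$-cell. Given $1$-cells $u:x\to y$ and $v:y\to x$, choose $1$-cells $w$ and $w'$ with $s(w)\simeq s(v)s(u)$ and $s(w')\simeq1_{sx}$. By the proposition, $w$ is a composite of $u$ and $v$, and $w'$ is an identity. Hence $[v][u]=1_x$ in $\pi_\lambda X'$ if and only if $w\approx_\lambda w'$. By induction, this means that $s(v)s(u)\approx_\lambda1_{sx}$. The same applies to the other composite.
\end{proof}

\section{Realization}\label{sec:real}

In this section we prove the converse of Corollary \ref{cor:saturated}. The following lemma is the inductive step, both for Postnikov towers and for cores.

\begin{lemma}\label{lem:step}
Let $X$ have a saturated marking, and let $r$ be a labelling of $(X')^{[n]}$ in an $O^1$-algebra $P$. Assume that one of the following conditions holds.
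\begin{itemize}
\item[(i)] The labelling $r$ is a presentation whose invertible cells are the marked ones.
\item[(ii)] We have $n=0$, and $r$ is an $m$-presentation for some $m\geq0$.
\end{itemize}
Then $P\simeq D(A,s_0)$, where $A$ is an $O$-algebra and $s_0$ is a surjective pointing by $X_0$. Moreover, a $1$-cell $u$ of $X$ is marked if and only if $r_0(u)$ is an invertible arrow of $A$.
\end{lemma}

\begin{proof}
Let $\alpha$ be a niche of $0$-cells, and choose a composite $a$ and a witness $(E,p,q)$ as in (S3). The maps $p$ and $q$ induce exact covers $E^{[n]}\to(X')^{[n]}$. Pulling back $r$ along them, we get labellings of $E^{[n]}$ in $\sigma_\alpha^*P$ and in $\sigma_a^*P$, which again satisfy (i) or (ii).

In case (i), both algebras corepresent the functor $\Lab^\natural(E^{[n]},-)$, by Proposition \ref{prop:UP}. In case (ii), both corepresent $\Lab(E^{[0]},-)$ on algebras in $m$-truncated spaces, by Lemma \ref{lem:truncated}. In either case they are equivalent. By Lemma \ref{lem:yoneda}, $P$ is representable, and Theorem \ref{thm:rep} provides $(A,s_0)$.

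Since $r_0$ and $r_1$ are surjective, the algebra $\pi_0\Ob P$ is a quotient of $X_1$ which has the property (S1) for $X'$. It is therefore $\pi X'$. The last assertion now follows from (S2), \ref{par:cocart}(b) and Theorem \ref{thm:rep}.
\end{proof}

\begin{lemma}\label{lem:postnikov}
If $X$ has a saturated marking, then $X^{[0]}$ admits a labelling which is a presentation of an algebra in spaces.
\end{lemma}

\begin{proof}
We first construct an $m$-presentation by $X^{[0]}$ for each $m\geq0$, by induction on $m$ and for all $X$ at once.

For $m=0$, take $A=\pi X$ and let $s_0$ be the quotient map. By (S1), $A^1(b)$ is a point if the frame $b$ contains a marked cell, and is empty otherwise. So $s_1$ exists and is surjective. The algebras $A^k$ are terminal for $k\geq2$, so the labelling extends uniquely.

For the inductive step, let $r$ be an $m$-presentation of an algebra $P$ by $(X')^{[0]}$. By Lemma \ref{lem:step}, we have $P\simeq D(C,s_0)$. Put $A=\kappa_0C$. Then $A^1=D(A,s_0)$ is the union of the components of $P$ which contain labels of marked $1$-cells. In particular, $A$ is $(m+1)$-truncated, and $r_0$ restricts to a surjective pointing $s_1$ of $A^1$ by the $1$-cells of $X^{[0]}$. An inclusion of components does not change path spaces, so $D(A^1,s_1)\simeq D(P,s_1)$. Furthermore, in dimensions at least two, $X^{[0]}$ contains every cell of $(X')^{[0]}$ whose frame it contains. Hence $r_k$ restricts to a pointing $s_{k+1}$ for each $k\geq1$, which is surjective whenever $r_k$ is. This gives an $(m+1)$-presentation.

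Let $A_m$ be the algebra obtained at stage $m$. By Lemma \ref{lem:truncated}, it corepresents $\Lab(X^{[0]},-)$ on algebras in $m$-truncated spaces. We thus get maps $A_{m+1}\to A_m$ which respect the labellings and exhibit $A_m$ as the $m$-truncation of $A_{m+1}$. Put $A=\varprojlim_mA_m$. By the convergence of Postnikov towers, $A_m$ is the $m$-truncation of $A$. By \eqref{eq:lim}, the labellings come from a labelling of $X^{[0]}$ in $A$. For $m\geq k$, the map $A^k\to(A_m)^k$ is obtained by taking path spaces $k$ times, so it is bijective on components. Hence all the pointings of this labelling are surjective.
\end{proof}

\begin{thm}\label{thm:realization}
If $X$ has a saturated marking, then it admits a labelling which is a presentation, and whose invertible cells are exactly the marked ones.
\end{thm}

\begin{proof}
We claim that each core $X^{[n]}$ has such a labelling, in an algebra $A_n$ in $\V_n$. For $n=0$ this is Lemma \ref{lem:postnikov}. For $n\geq1$, apply the claim for $n-1$ to $X'$, and then apply Lemma \ref{lem:step}(i). The resulting algebra has its hom objects in $\V_{n-1}$, so it is an algebra in $\V_n$. It is presented by $X^{[n]}$ because $(X^{[n]})'=(X')^{[n-1]}$.

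By Lemma \ref{lem:core}, $X^{[n]}$ also presents $\kappa_nA_{n+1}$, with the same invertible cells. Proposition \ref{prop:UP} gives an equivalence $A_n\simeq\kappa_nA_{n+1}$ which respects the labellings. The colimit $A$ of the $A_n$, taken in presheaves, is therefore an algebra in $\V$ with $\kappa_nA\simeq A_n$. By \eqref{eq:cores}, the labellings assemble into a labelling of $X$ in $A$. Up to dimension $n$, it is the labelling of $X^{[n]}$ in $\kappa_nA$. So its pointings are surjective, and its invertible cells are the marked ones.
\end{proof}

\section{The comparison theorems}\label{sec:main}

\begin{thm}\label{thm:pres}
Forgetting the labels and marking the invertible cells defines an equivalence $\Pres\simeq\Sat$ over the category of operads. In particular, $\Pres$ is an ordinary category.
\end{thm}

\begin{proof}
The functor is well defined by Corollary \ref{cor:saturated}, and essentially surjective on each fibre by Theorem \ref{thm:realization}. Let $(X,A,s)$ and $(Y,B,t)$ be presentations, and let $\varphi:X\to Y$ preserve marked cells. Then $\varphi^*t$ lies in $\Lab^\natural(X,\varphi^*B)$. By \ref{par:lab} and Proposition \ref{prop:UP}, the space of morphisms over $\varphi$ is contractible.
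\end{proof}

We thus have a functor $\Sat(O)\simeq\Pres(O)\to\Alg_O(\V)$, which we denote by $X\mapsto|X|$.

\begin{thm}\label{thm:marked}
The functor $X\mapsto|X|$ exhibits $\Alg_O(\V)$ as the localization of $\Sat(O)$ at the exact fibrewise surjections. The same holds after restriction over any full subcategory of $\Alg_O(\V)$ which is closed under equivalences.
\end{thm}

\begin{proof}
By Proposition \ref{prop:flexible} and Lemma \ref{lem:flexible}, each such restriction is a localization at the maps which it inverts. If $\varphi:X\to Y$ is an exact fibrewise surjection, then $\varphi$ pulls back the presentation of $|Y|$ to a presentation by $X$ whose invertible cells are the marked ones. So $|\varphi|$ is an equivalence by Proposition \ref{prop:UP}.

Conversely, suppose that $|\varphi|$ is an equivalence. Apply Lemma \ref{lem:span}(a) with $Z=X$, $j=p=1$ and $q=|\varphi|$. It gives maps $X\to E$, $E\to X$ and $E\to Y$ whose composites are $1_X$ and $\varphi$, and such that the last two maps are exact fibrewise surjections. Any functor which inverts these two maps also inverts $\varphi$.
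\end{proof}

\begin{prop}\label{prop:universal}
In a multitopic algebra, the universal cells are the canonically marked ones, and every composite has a strong witness. The canonical marking identifies $\Mlt(O)$ with the full subcategory of $\Sat(O)$ formed by the $X$ such that $|X|$ is an algebra in $\Vc$.
\end{prop}

\begin{proof}
Universal cells are marked by Proposition \ref{prop:canonical}. By the same proposition and Theorem \ref{thm:realization}, the marked cells are the invertible cells of a presentation. They are therefore universal, by means of strong witnesses (Proposition \ref{prop:witness}). Every composite is the target of a universal cell, as one sees by lifting an identity along $q$. This proves the first sentence, and shows that $\Mlt(O)$ is a full subcategory of $\Sat(O)$.

Let $s$ be a presentation of $A$ by $X$. The values of the algebras $A^k$ are, up to equivalence, exactly the values of $A$ and their iterated hom objects. So, by Corollary \ref{cor:saturated}, $A$ is an algebra in $\Vc$ if and only if $\pi=\pi_\infty$ as quotients, for $X$ and all its shifts. When these quotients agree, so do their algebra structures, by the last assertion of Proposition \ref{prop:witness}. By (S1) and (S2), the algebras $\pi$ and the saturated marking determine each other. Hence $A$ is an algebra in $\Vc$ if and only if the marking by invertible cells is the canonical one.
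\end{proof}

\begin{thm}\label{thm:main}
For every operad $O$, the functor $\Mlt(O)\to\Alg_O(\Vc)$, $X\mapsto|X|$, exhibits $\Alg_O(\Vc)$ as the localization of $\Mlt(O)$ at the fibrewise surjections. In particular, the corresponding localization of the category of multitopic $\omega$-categories is the $\infty$-category of coinductively complete $(\infty,\infty)$-categories.
\end{thm}

\begin{proof}
Fibrewise surjections between multitopic algebras are exact, by Proposition \ref{prop:canonical}. The theorem therefore follows from Theorem \ref{thm:marked} and Proposition \ref{prop:universal}.
\end{proof}

\begin{cor}\label{cor:folds}
Let $X$ and $Y$ be multitopic $O$-algebras. We have $|X|\simeq|Y|$ if and only if there is a span of fibrewise surjections $X\leftarrow E\to Y$. Two cells $a$ and $b$ in the same frame of $X$ have equivalent labels if and only if there is such a span between $X\langle a\rangle$ and $X\langle b\rangle$.
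\end{cor}

\begin{proof}
Given a span, $E$ is a multitopic algebra by Lemma \ref{lem:reflect}, so that $|X|\simeq|E|\simeq|Y|$. The converse is Lemma \ref{lem:span}(a), with $C$ the unique algebra over the empty operad. A span between $X\langle a\rangle$ and $X\langle b\rangle$ exists if and only if $b$ is a composite of $(1;a)$. This holds if and only if the frame $(1;a;b)$ contains a universal cell, that is, an invertible one.
\end{proof}

\begin{cor}\label{cor:inftyn}
The localization at the fibrewise surjections of the category of multitopic $O$-algebras in which all cells of dimension $>n$ are universal is $\Alg_O(\V_n)$. In particular, for $O=\eta$ and $n=0$, multitopic $\omega$-groupoids have the homotopy theory of spaces.
\end{cor}

\begin{proof}
By Lemma \ref{lem:core} and Proposition \ref{prop:UP}, we have $X=X^{[n]}$ if and only if $\kappa_n|X|\to|X|$ is an equivalence. As $\V_n\subset\Vc$, we may apply Theorem \ref{thm:marked} and Proposition \ref{prop:universal}.
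\end{proof}

We end by returning to operads. Use the first convention of \ref{par:slice}, and let $\mathrm{Com}$ be the terminal operad. Define a \emph{multitopic $\infty$-operad} to be a $\mathrm{Com}$-opetopic set $X$ such that $X'$ is a multitopic algebra and all cells of $X$ of dimension at least two are universal. No composites of $0$-cells are required.

\begin{cor}\label{cor:operads}
The $\infty$-category of $\infty$-operads, which is presented by dendroidal sets and by simplicial operads \cite{CM}, is a localization of the category of multitopic $\infty$-operads.
\end{cor}

\begin{proof}
Let $\mathcal B$ be the $\infty$-category of pairs $(S,P)$, with $S$ a set and $P$ a $\mathrm{Com}^+_S$-algebra in spaces. By Theorem \ref{thm:pres} and the proof of Corollary \ref{cor:inftyn}, the category of multitopic $\infty$-operads is $\mathcal B\times_\bA\Pres$. Its projection to $\mathcal B$ is flexible. By Proposition \ref{prop:slice} and \ref{par:facts}(a), $\mathcal B$ is the $\infty$-category of $\infty$-operads $Q$ equipped with an essentially surjective map from a set. The functor from $\mathcal B$ which retains only $Q$ is flexible, by the proof of Proposition \ref{prop:flexible}. We apply Lemma \ref{lem:flexible} to the composite.
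\end{proof}

\end{document}
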